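\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Build}{\textsc{Build}}
\newcommand{\Split}{\textsc{Split}}
\newcommand{\Hang}{\textsc{Hang}}
\newcommand{\Sweep}{\textsc{Sweep}}

\begin{document}
\title{Low-Stretch Spanning Trees for Graphs of Bounded Pathwidth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lee and Sidiropoulos showed that every weighted graph of pathwidth $k$ embeds into a random tree with expected stretch $k^{O(k^3)}$. Their trees may use edges that are not in the graph. It has been conjectured that a bound depending only on $k$ also holds for spanning trees.

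We prove this conjecture with the optimal bound: every connected weighted graph of pathwidth $k$ has a random spanning tree in which every pair of vertices has expected stretch $O(k)$. This is an exponential improvement even when the tree need not be a subgraph. To keep detours from compounding in our recursive construction, we adapt the alternating left and right sweeps with which Klein, Olver and Yeoh cover the near minimum cuts of a graph by a laminar family.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a connected graph on $n$ vertices with edge lengths $\ell(e)>0$. A random spanning tree $T$ of $G$ has \emph{stretch} $\alpha$ if $\E[d_T(u,v)]\le \alpha\, d_G(u,v)$ for all $u,v\in V$. Such trees were introduced by Alon, Karp, Peleg and West~\cite{AKPW95}, and they reduce many problems on graphs to problems on trees at the cost of a factor $\alpha$.

Stretch $\Omega(\log n)$ is unavoidable even in graphs of treewidth two~\cite{GNRS04}. Pathwidth behaves differently: Lee and Sidiropoulos~\cite{LS13} proved that graphs of pathwidth $k$ embed into random trees with stretch $k^{O(k^3)}$, regardless of $n$. However, their trees are only \emph{dominating}, meaning that they never shrink a distance. They need not be subgraphs of $G$. It has been conjectured that bounded pathwidth also gives bounded stretch for spanning trees; see Borradaile, Chambers, Eppstein, Maxwell and Nayyeri~\cite{BCEMN20}. These authors treat two special cases, obtaining stretch $O(b^2)$ for unweighted graphs of bandwidth $b$ and average stretch $O(c^2)$ for unweighted graphs of cutwidth $c$. Both parameters are upper bounds on the pathwidth.

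We prove the conjecture and determine the dependence on $k$.

\begin{theorem}\label{thm:main}
Let $G$ be a connected graph of pathwidth at most $k$ with positive edge lengths. Then $G$ has a random spanning tree $T$ with
\[
\E[d_T(u,v)]\le O(k)\cdot d_G(u,v)\qquad\text{for all }u,v\in V.
\]
Given a path decomposition of width $k$, the tree can be sampled in polynomial time.\footnote{We count an operation on real numbers, or the drawing of a random real number, as one step.}
\end{theorem}

The bound is tight up to the constant, even for dominating trees (Appendix~\ref{app}). So the theorem also closes the gap between $\Omega(k)$ and $k^{O(k^3)}$ in the setting of~\cite{LS13}. It improves the bounds of~\cite{BCEMN20} to $O(b)$ and $O(c)$, now for arbitrary lengths. Since a graph excluding a forest $F$ as a minor has pathwidth at most $|V(F)|-2$~\cite{BRST91}, it gives stretch $O(|V(F)|)$ for such graphs.

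The theorem can also be read as a statement about cuts. Fix a root, and for an edge $f$ of a spanning tree $T$ let $S_f$ be the component of $T-f$ that avoids the root. The sets $S_f$ form a laminar family, and each cut $\delta(S)$ is covered by the cuts $\delta(S_f)$ with $f\in T\cap\delta(S)$. By a standard duality~\cite{Rac08,AF09}, this cover is cheap.

\begin{corollary}\label{cor:cuts}
Let $G$ be a connected graph of pathwidth at most $k$ with capacities $c(e)>0$. Then $G$ has a random spanning tree $T$ such that for every $S\subseteq V$,
\[
\E\Big[\sum_{f\in T\cap\delta(S)}c(\delta(S_f))\Big]\le O(k)\cdot c(\delta(S)).
\]
\end{corollary}

\subsection{Our Approach}

A shortest path from the first bag of a path decomposition to the last one meets every bag, so deleting it lowers the width. The natural first attempt is to put such a path into the tree, divide the remaining vertices into connected clusters, link the clusters to the path, and recurse inside each of them. We show how to carry out this step in Lemma~\ref{lem:hang}. Iterating it already gives a bound independent of $n$, but the bound is $2^{O(k)}$.

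The loss arises because a cluster generally reaches the path only through other clusters. Once those are replaced by their own trees, the connection becomes longer by a constant factor, and these factors multiply over $k$ levels of recursion. In each cluster we can protect one shortest path from this effect, simply by placing it in the tree. But many connections may pass through the same cluster, and we must decide which one to protect.

A similar difficulty occurs in the work of Klein, Olver and Yeoh~\cite{KOY26} on thin trees. They cover every near minimum cut by a constant number of sets from one laminar family, although repeated uncrossing makes the excess of a cut grow. Their solution is to regard the cuts as intervals, to insert a whole chain of intervals in each recursive call, and to reverse the direction of the chain from one level to the next. A few consecutive levels then take care of both ends of any interval.

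We use this idea, though none of their theorems, to choose the protected paths. The clusters form a rooted tree, and each occupies an interval of bags. We protect the chain of clusters that reaches farthest to the left. In every subtree hanging from this chain we protect the chain that reaches farthest to the right, and we continue alternately. One direction alone would not do: if the clusters form a path running to the right, each leftward chain may consist of a single cluster. With alternation, any two consecutive chains together meet every bag used by the clusters below them. Consequently, a cluster in which a connection changes chains for the $j$th time has width smaller by about $j/2$.

This suggests shrinking a cluster whose width has dropped by $D$ until its radius is a small multiple of $1/D^2$ times the original radius. The detours along any connection then form a convergent series. Shrinking a cluster this far costs only $O(\log^4(2+D))$ in stretch, which we charge to the $D$ units of width that were lost. The total charge is $O(k)$.

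We have made no attempt to optimize the constants.

\subsection{Related Work}

For general graphs, the optimal stretch for dominating trees is $\Theta(\log n)$~\cite{FRT04}. For spanning trees, Elkin, Emek, Spielman and Teng~\cite{EEST08} gave the first polylogarithmic bound, Abraham and Neiman~\cite{AN19} obtained $O(\log n\log\log n)$, and a recent preprint of Hajiaghayi~\cite{Haj26} gives a logarithmic bound. Bounds independent of $n$ are known for outerplanar graphs~\cite{GNRS04} and, with exponential dependence on $k$, for $k$-outerplanar graphs~\cite{CGNRS06,Eme11}. Abraham, Filtser, Gupta and Neiman~\cite{AFGN22} embed graphs of pathwidth $k$ into $\ell_1$ with distortion $O(\sqrt k)$ by repeatedly deleting shortest paths as above. Their embedding does not produce trees.

Several of our tools come from this literature. The division of a cluster into a ball and cones is the star decomposition of~\cite{EEST08}, and protecting one path per cluster is the highway idea of~\cite{AN19}. We choose cones using exponential shifts~\cite{MPX13}, truncated as in~\cite{Fil19}, together with nets on shortest paths as in~\cite{AGGNT19}. Clustering vertices at a scale proportional to their distance from a fixed set is familiar from Lipschitz extension~\cite{LN05} and from the peeling lemma of~\cite{LS09}. We prove the versions we need, because our error bounds must depend on the width that is lost rather than on $n$ or $k$.

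\section{Preliminaries}

For $X\subseteq V$, let $d_X$ denote distance in the induced subgraph $G[X]$. We call $X$ connected if $G[X]$ is connected, and we often identify a path with its vertex set. All constants hidden in $O(\cdot)$ are absolute.

\subsection{Path Decompositions}

A \emph{path decomposition} of width $k$ is a sequence of bags $B_1,\dots,B_N\subseteq V$, each of size at most $k+1$, such that every edge has both ends in some bag and every vertex lies in a nonempty set of consecutive bags. We fix one for the rest of the paper.

\begin{definition}[Range and Width]
For $X\subseteq V$, the \emph{range} of $X$ is $I(X)=\{i: B_i\cap X\ne\emptyset\}$, and the \emph{width} of $X$ is $w(X)=\max_i|B_i\cap X|$.
\end{definition}

Thus $w(V)\le k+1$, and $w$ is monotone under inclusion.

\begin{fact}\label{fact:spine}
If $X$ is nonempty and connected, then $I(X)$ is an interval, and there is a shortest path $P$ of $G[X]$ with $w(X\setminus P)\le w(X)-1$.
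\end{fact}
\begin{proof}
Adjacent vertices have intersecting ranges, which gives the first claim. Let $P$ be a shortest path in $G[X]$ between a vertex in the first bag meeting $X$ and a vertex in the last such bag. The first claim, applied to $P$, shows that $I(P)=I(X)$.
\end{proof}

We call such a path a \emph{spine} of $X$. It may consist of one vertex.

\subsection{Clusters}

\begin{definition}[Clusters]
A \emph{cluster} is a connected set $X$ with a root $r_X\in X$. Its \emph{radius} is $\rad(X)=\max_{v\in X}d_X(r_X,v)$. The \emph{depth} of a spanning tree $T$ of $G[X]$ is $\max_{v\in X}d_T(r_X,v)$.
\end{definition}

Each random step of our algorithm takes a set $A$ and returns disjoint clusters inside $A$.

\begin{definition}[Cut Edges and Loss]
Let $e$ be an edge of $G[A]$. If both ends of $e$ lie in one of the returned clusters $Y$, the \emph{loss} of $e$ in this step is $\xi(e)=w(A)-w(Y)$. Otherwise $e$ is \emph{cut}, and its loss is $\xi(e)=w(A)$.
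\end{definition}

\section{Constructing the Spanning Tree}

We prove the following rooted statement by induction on the width. Its first part makes the induction possible, since the constant there does not grow with $w(X)$.

\begin{theorem}\label{thm:rooted}
There is an absolute constant $K$ such that every cluster $X$ has a random spanning tree $T$ of $G[X]$ with the following properties.
\begin{enumerate}
\item[(i)] With probability one, $T$ has depth at most $3\,\rad(X)$.
\item[(ii)] Every edge $e=uv$ of $G[X]$ satisfies $\E[d_T(u,v)]\le K\,w(X)\,\ell(e)$.
\end{enumerate}
\end{theorem}

Section~\ref{sec:partition} supplies the random partitions, and Section~\ref{sec:algorithm} describes the algorithm. We prove (i) in Section~\ref{sec:depth} and (ii) in Section~\ref{sec:stretch}.

\subsection{Partitioning a Cluster}\label{sec:partition}

Both of our partitioning steps rest on the next lemma. One should think of $f(x)$ as the cost of entering the set $A$ at the vertex $x$. The lemma divides $A$ into clusters with one entrance each, at the price of a small detour.

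\begin{lemma}\label{lem:cones}
Let $A\subseteq V$, $f:A\to[0,\infty]$, $R>0$ and $\theta\in(0,1]$. Suppose that
\[
\varphi(v):=\min_{x\in A}\big(f(x)+d_A(x,v)\big)\le R\qquad\text{for all }v\in A.
\]
There is a random partition of $A$ into clusters such that
\begin{enumerate}
\item[(a)] $f(r_Y)+d_Y(r_Y,v)\le\varphi(v)+\theta R$ for every cluster $Y$ and every $v\in Y$, and
\item[(b)] every edge $e$ of $G[A]$ satisfies
\begin{equation}\label{eq:cutprob}
\Pr[e\text{ is cut}]\le O\Big(\frac{\ell(e)}{\theta R}\Big)\cdot\E\Big[\log\frac{2+\xi(e)}{\theta}\Big].
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For each $v\in A$, fix a vertex $x_v$ attaining $\varphi(v)$ and a shortest path from $x_v$ to $v$ in $G[A]$. Call this the \emph{access path} of $v$. Let $\sigma=\theta R/4$. We remove clusters in rounds $\nu=1,2,\dots$, maintaining that the access path of every remaining vertex consists of remaining vertices.

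In round $\nu$ we treat each connected component $C$ of the remaining graph as follows. Take a spine of $C$, and let $N_C$ be a maximal set of spine vertices at pairwise $d_C$-distance at least $\sigma$. For $z\in N_C$ and $v\in C$ define
\[
s_z(v)=f(x_z)+d_C(x_z,v)-\varphi(v).
\]
By the invariant, $x_z\in C$ and $s_z(z)=0$. For each $z\in N_C$, draw $\rho_z\in[2\sigma,4\sigma]$ independently, with density proportional to $\exp(-\lambda_\nu\rho)$, where
\[
\lambda_\nu=\frac{1}{2\sigma}\ln\Big(1+\frac{\nu^3}{\theta}\Big).
\]
The \emph{bid} of $z$ for $v$ is $\rho_z-s_z(v)$. Let $Y_z$ be the set of vertices of $C$ for which the bid of $z$ is positive and larger than all other bids. Ties have probability zero, and we ignore them. Each nonempty $Y_z$ is removed and becomes a cluster with root $x_z$.

\medskip\noindent\emph{The clusters and the invariant.}
We have $|\varphi(y)-\varphi(v)|\le d_C(y,v)$ for $y,v\in C$. Hence $|s_z(y)-s_z(v)|\le2d_C(y,v)$, and the quantity $q(y,v)=d_C(y,v)+\varphi(y)-\varphi(v)$ is nonnegative. By the triangle inequality,
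\begin{equation}\label{eq:slack}
s_z(v)\le s_z(y)+q(y,v)\qquad\text{for all }z\in N_C,
\end{equation}
with equality if $y$ is on a shortest path from $x_z$ to $v$ in $G[C]$.

Let $v\in Y_z$ and let $y$ be on such a path. In passing from $v$ to $y$, the bid of $z$ rises by exactly $q(y,v)\ge0$, and no other bid rises by more. So $y\in Y_z$. It follows that $Y_z$ is connected and contains $x_z$, and that $d_{Y_z}(x_z,v)=d_C(x_z,v)$. Since $s_z(v)<\rho_z\le\theta R$, this proves (a).

If $y$ is on the access path of $v$, then $q(y,v)=0$. By \eqref{eq:slack}, a positive bid for $y$ implies a positive bid for $v$. So $v$ is removed whenever $y$ is, and the invariant is maintained.

Every spine vertex $v$ is at distance less than $\sigma$ from some $z\in N_C$. Then $s_z(v)<2\sigma\le\rho_z$, so $v$ is removed. Therefore each component at the start of round $\nu$ has width at most $w(A)-\nu+1$. In particular there are at most $w(A)$ rounds.

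\medskip\noindent\emph{The probability of cutting an edge.}
Fix $e=uv$, and let $\nu(e)$ be the first round in which $u$ or $v$ is removed. By the previous paragraph, $\nu(e)\le1+\xi(e)$, whether or not $e$ is cut. Condition on the first $\nu-1$ rounds, and suppose that $u$ and $v$ both remain, in the component $C$.

Only a point $z$ with $s_z(u)<4\sigma\le R$ can bid positively for $u$. Such a point has $d_C(x_z,u)\le2R$ and $d_C(x_z,z)\le R$. Any two such points are thus within distance $6R$ of each other. As they lie on a shortest path and are at least $\sigma$ apart, there are at most $6R/\sigma+1\le25/\theta$ of them.

Fix one such $z$, and condition also on all $\rho_{z'}$ with $z'\ne z$. There is a threshold $\tau$ such that $u\in Y_z$ exactly when $\rho_z>\tau$. Each bid changes by at most $2\ell(e)$ between $u$ and $v$, so $\rho_z>\tau+4\ell(e)$ implies $v\in Y_z$. At a point $\rho\in[2\sigma,4\sigma]$, the density of $\rho_z$ equals
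\[
\lambda_\nu\Big(\Pr[\rho_z>\rho]+\frac{1}{\exp(2\sigma\lambda_\nu)-1}\Big)
=\lambda_\nu\Big(\Pr[\rho_z>\rho]+\frac{\theta}{\nu^3}\Big).
\]
Consequently
\[
\Pr[u\in Y_z,\ v\notin Y_z]\le4\ell(e)\lambda_\nu\Big(\Pr[u\in Y_z]+\frac{\theta}{\nu^3}\Big).
\]
Average over the other shifts, sum over the at most $25/\theta$ choices of $z$, and add the same bound with $u$ and $v$ exchanged. Summing over the rounds then gives
\[
\Pr[e\text{ is cut}]\le8\ell(e)\sum_{\nu\ge1}\lambda_\nu\Big(\Pr[\nu(e)=\nu]+\frac{25}{\nu^3}\Big).
\]
Since $\ln(1+\nu^3/\theta)\le\ln(1+1/\theta)+3\ln\nu$, we have $\sum_\nu\lambda_\nu/\nu^3=O(\lambda_1)$. So the right-hand side is $O(\ell(e))\cdot\E[\lambda_{\nu(e)}]$, and (b) follows from $\nu(e)\le1+\xi(e)$.
\end{proof}

A \emph{link} of a cluster $Y$ is an edge of $G$ joining $r_Y$ to a vertex outside $Y$. Our first step reduces the radius while nearly preserving distances from the root.

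\begin{lemma}\label{lem:split}
Let $X$ be a cluster, let $R\ge\rad(X)$ be positive, and let $0<\theta\le1/12$. There is a random partition $\Split(X,R,\theta)$ of $X$ into clusters of radius at most $3R/4$. One of them, $X_0$, has root $r_X$, and each of the others comes with a link to a vertex of $X_0$. Furthermore,
\begin{enumerate}
\item[(a)] in the graph formed by the links and the edges inside clusters, each $v\in X$ is at distance at most $(1+3\theta)d_X(r_X,v)$ from $r_X$, and
\item[(b)] every edge $e$ of $G[X]$ satisfies \eqref{eq:cutprob}.
\end{enumerate}
\end{lemma}

\begin{proof}
Draw $\rho$ uniformly from $[R/3,2R/3]$, and let $X_0=\{v\in X:d_X(r_X,v)\le\rho\}$. On $A=X\setminus X_0$ define
\[
f(x)=\min\{d_X(r_X,y)+\ell(yx): y\in X_0,\ yx\in E\},
\]
where the minimum of the empty set is $\infty$. A shortest path from $r_X$ does not return to $X_0$ after leaving it, so $\varphi(v)=d_X(r_X,v)\le R$ on $A$. Apply Lemma~\ref{lem:cones}, and give each resulting cluster $Y$ the link attaining $f(r_Y)$.

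Since $f(r_Y)>R/3$, we have $\rad(Y)\le R+\theta R-R/3\le3R/4$. Distances from $r_X$ to vertices of $X_0$ are unchanged. The distance to $v\in A$ grows by at most $\theta R\le3\theta\,d_X(r_X,v)$, which proves (a). An edge $e$ has exactly one end in $X_0$ with probability at most $3\ell(e)/R$. If both ends lie in $A$, its loss relative to $A$ is at most its loss relative to $X$. So (b) follows from Lemma~\ref{lem:cones}.
\end{proof}

Our second step places a prescribed shortest path in the tree.

\begin{lemma}\label{lem:hang}
Let $X$ be connected, let $P$ be a shortest path of $G[X]$, and write $t(v)=d_X(v,P)$. There is a random partition $\Hang(X,P)$ of $X\setminus P$ into clusters, each with a link to a vertex of $X$, such that the following hold.
\begin{enumerate}
\item[(a)] Let $\gamma\ge1$, and give each cluster $Y$ any spanning tree of depth at most $\gamma\,\rad(Y)$. These trees, the links and $P$ form a spanning tree $T$ of $G[X]$ with
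\[
d_T(u,v)\le d_X(u,v)+16\gamma\,(t(u)+t(v))\qquad\text{for all }u,v\in X.
\]
\item[(b)] With losses measured relative to $X$, every edge $e=uv$ of $G[X]$ satisfies
\[
(\ell(e)+t(u)+t(v))\cdot\Pr[e\text{ is cut}]\le O(\ell(e))\cdot\E[\log(2+\xi(e))].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Draw $\beta$ uniformly from $[0,1)$. For $j\in\mathbb Z$ let $R_j=2^{j+\beta}$, and define the \emph{ring} $A_j=\{v\in X:R_j/2<t(v)\le R_j\}$. On $A_j$ define
\[
f(x)=\min\{t(y)+\ell(yx): y\in X,\ t(y)\le R_j/2,\ yx\in E\}.
\]
The function $t$ increases along a shortest path from $P$ to $v$, so $\varphi(v)=t(v)\le R_j$ on $A_j$. Apply Lemma~\ref{lem:cones} to each nonempty ring, with $R=R_j$ and $\theta=1$. Give each cluster $Y\subseteq A_j$ the link attaining $f(r_Y)$. This link has length at most $f(r_Y)$, and $f(r_Y)+\rad(Y)\le2R_j$.

Every link leads to $P$ or to a ring of smaller index, so $T$ is a spanning tree. From a vertex of $A_j$, the walk in $T$ to the root of its cluster and across the link has length at most $2\gamma R_j$. Hence $v\in A_j$ reaches some $p_v\in P$ within distance
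\[
\sum_{i\le j}2\gamma R_i=4\gamma R_j\le8\gamma\,t(v).
\]
For $v\in P$ put $p_v=v$. As $P$ is a shortest path,
\[
d_T(p_u,p_v)=d_X(p_u,p_v)\le d_X(u,v)+8\gamma\,(t(u)+t(v)),
\]
and (a) follows.

For (b), assume $t(u)\le t(v)$. If $t(u)\le\ell(e)$, the left-hand side is at most $4\ell(e)$. Otherwise its first factor is at most $4t(u)$. In this case $u$ and $v$ lie in different rings with probability at most $\log_2(t(v)/t(u))\le2\ell(e)/t(u)$. If they lie in the same ring $A_j$, then $R_j\ge t(u)$ and $w(A_j)\le w(X)$, so Lemma~\ref{lem:cones}(b) gives the claim.
\end{proof}

\subsection{Algorithm}\label{sec:algorithm}

We now describe the procedure $\Build(X)$, which returns the tree of Theorem~\ref{thm:rooted}. It shrinks the clusters, decides which path to protect in each of them, and then deletes spines and recurses. If $X$ is a single vertex, it returns the trivial tree. Otherwise, let $\Delta=\rad(X)>0$ and set
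\[
\Lambda=3089,\qquad M=7\Lambda,\qquad R_i=(3/4)^i\Delta,\qquad\theta_i=\frac{1}{12(i+1)^2}.
\]

\paragraph{Phase 1: shrinking.}
We generate clusters in levels, where a cluster at level $i$ has radius at most $R_i$. The only cluster at level $0$ is $X$. A cluster $Y$ at level $i$ is \emph{final} if
\begin{equation}\label{eq:final}
R_i\le\frac{\Delta}{M\,(1+w(X)-w(Y))^2}.
\end{equation}
If $Y$ is not final, we call $\Split(Y,R_i,\theta_i)$, keep the links it creates, and place its clusters at level $i+1$. By \eqref{eq:final}, there are $O(\log(1+w(X)))$ levels.

The final clusters partition $X$, and the links join them into a tree $\cT$. Indeed, each call to $\Split$ replaces a cluster by a star of clusters whose center keeps the old root. We root $\cT$ at the cluster containing $r_X$. Every other final cluster $F$ then has exactly one link, which joins $r_F$ to a vertex in the parent of $F$.

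\paragraph{Phase 2: sweeping.}
We partition the nodes of $\cT$ into downward paths, called \emph{chains}, by calling the following procedure on the root of $\cT$ with $j=1$.

\begin{quote}
\textbf{Procedure} $\Sweep(F,j)$.
\begin{enumerate}
\item Among the descendants of $F$ in $\cT$, including $F$, choose $F'$ to minimize $\min I(F')$ if $j$ is odd, and to maximize $\max I(F')$ if $j$ is even.
\item Make the path of $\cT$ from $F$ to $F'$ a chain of \emph{rank} $j$.
\item Call $\Sweep(F'',j+1)$ for each node $F''$ outside this chain whose parent is on the chain.
\end{enumerate}
\end{quote}

Each final cluster $F$ now receives a \emph{protected path} $P_F$. If $F$ is the last node of its chain, then $P_F$ is the single vertex $r_F$. Otherwise, the link of the next node on the chain ends at a vertex of $F$, and $P_F$ is a shortest path in $G[F]$ from $r_F$ to this vertex.

\paragraph{Phase 3: recursing.}
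For each final cluster $F$, call $\Hang(F,P_F)$. For each cluster $Y$ that this returns, choose a spine $P_Y$ and call $\Hang(Y,P_Y)$. For each cluster $Z$ returned by the latter call, let $T_Z=\Build(Z)$. By Fact~\ref{fact:spine}, $w(Z)\le w(X)-1$, so the recursion terminates.

As in Lemma~\ref{lem:hang}(a), assemble the trees $T_Z$ into spanning trees $T_Y$, and these into spanning trees $T_F$. Return the spanning tree $T$ formed by the trees $T_F$ and the links of Phase 1.

\medskip
All calls use fresh randomness. In the next two subsections we assume that Theorem~\ref{thm:rooted} holds for the recursive calls.

\subsection{Analysis of the Depth}\label{sec:depth}

We begin with the effect of Phase 3 on a single final cluster.

\begin{lemma}\label{lem:inflate}
For every final cluster $F$, the tree $T_F$ contains $P_F$, and $d_{T_F}(r_F,v)\le\Lambda\,d_F(r_F,v)$ for all $v\in F$.
\end{lemma}
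\begin{proof}
Each $T_Z$ has depth at most $3\,\rad(Z)$. In a cluster $Y$, every vertex is within distance $2\,\rad(Y)$ of $P_Y$. By Lemma~\ref{lem:hang}(a) with $\gamma=3$, the depth of $T_Y$ is therefore at most $(1+16\cdot3\cdot4)\rad(Y)=193\,\rad(Y)$.

Now apply Lemma~\ref{lem:hang}(a) to $F$ with $\gamma=193$. Since $r_F\in P_F$, we have $t(r_F)=0$ and $t(v)\le d_F(r_F,v)$. The claim follows from $1+16\cdot193=\Lambda$.
\end{proof}

Let $Y$ be a cluster at any level of Phase 1, and let $v\in Y$. The final clusters inside $Y$ form a subtree of $\cT$ whose top cluster has root $r_Y$. A \emph{connection} from $r_Y$ to $v$ is a path that descends this subtree. It enters each final cluster $F$ at $r_F$, and follows a shortest path of $G[F]$ to the next link or to $v$. All connections from $r_Y$ to $v$ have the same length.

\begin{lemma}\label{lem:connection}
A connection from $r_Y$ to $v$ has length at most $2d_Y(r_Y,v)$.
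\end{lemma}
\begin{proof}
We show by downward induction on the level $i$ of $Y$ that the length is at most $d_Y(r_Y,v)\prod_{h\ge i}(1+3\theta_h)$. This is clear if $Y$ is final. Otherwise, the path given by Lemma~\ref{lem:split}(a) consists of at most one link and at most two shortest paths, each of which starts at the root of a cluster at level $i+1$. Apply the induction hypothesis to these shortest paths. Finally, $\prod_{h\ge0}(1+3\theta_h)\le\exp(\pi^2/24)<2$.
\end{proof}

These two lemmas only bound the depth of $T$ by $2\Lambda\Delta$. To recover the constant $3$, we use the alternation in Phase 2.

\begin{lemma}\label{lem:sweep}
If a final cluster $F$ lies on a chain of rank $j$, then $w(F)\le w(X)-\lfloor(j-1)/2\rfloor$.
\end{lemma}
\begin{proof}
The path of $\cT$ from the root to $F$ meets one chain of each rank $1,\dots,j$. Let $U_a\subseteq X$ be the union of all clusters on the chain of rank $a$. The sets $U_1,\dots,U_j$ are disjoint and connected, a link joins $U_a$ to $U_{a+1}$, and $F\subseteq U_j$.

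Fix $i\in I(F)$ and $a$ with $1\le a\le j-2$. The cluster $F$ descends from the top nodes of the chains of ranks $a$ and $a+1$, so it was a candidate in step 1 of both corresponding calls to $\Sweep$. One of these calls minimized the left end of the range, and the other maximized the right end. Thus $I(U_a\cup U_{a+1})$ contains an index at most $i$ and an index at least $i$. It is an interval by Fact~\ref{fact:spine}, so it contains $i$.

Taking $a=1,3,5,\dots$, we find $\lfloor(j-1)/2\rfloor$ distinct vertices of $X\setminus F$ in $B_i$. This holds for every bag that meets $F$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rooted}(i)]
Fix $v\in X$ and consider a connection from $r_X$ to $v$. By Lemma~\ref{lem:connection}, its length is at most $2\Delta$. It visits chains of ranks $1,\dots,m$, for some $m$. Let $F_j$ be the last cluster it visits on the chain of rank $j$.

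The path from $r_X$ to $v$ in $T$ uses the same links. In every visited cluster $F$ other than $F_1,\dots,F_m$, it follows the protected path $P_F$, which is as short as the corresponding part of the connection. In $F_j$ it has length at most $\Lambda\,\rad(F_j)$, by Lemma~\ref{lem:inflate}.

Lemma~\ref{lem:sweep} gives $1+w(X)-w(F_j)\ge j/2$. Since $F_j$ is final, \eqref{eq:final} then gives $\rad(F_j)\le4\Delta/(Mj^2)$. Therefore
\[
d_T(r_X,v)\le2\Delta+\frac{4\Lambda\Delta}{M}\sum_{j\ge1}\frac1{j^2}=2\Delta+\frac47\cdot\frac{\pi^2}{6}\,\Delta\le3\Delta.\qedhere
\]
\end{proof}

\subsection{Analysis of the Stretch}\label{sec:stretch}

Fix an edge $e=uv$ of $G[X]$. We say that $e$ \emph{survives} if both of its ends lie in one of the clusters $Z$ on which $\Build(X)$ recurses. Define the random variable
\[
D=\begin{cases}w(X)-w(Z)&\text{if $e$ survives in $Z$,}\\ w(X)&\text{otherwise.}\end{cases}
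\]
Then $D\ge1$ always. The next lemma charges the stretch incurred in the current call to the width that $e$ loses.

\begin{lemma}\label{lem:charge}
There is an absolute constant $K$ such that
\[
\E\big[d_T(u,v)\cdot\mathbf 1\{e\text{ does not survive}\}\big]\le K\,\ell(e)\,\E[D].
\]
\end{lemma}

\begin{proof}
Say that a step \emph{acts on} $e$ if its input contains both ends of $e$. Outside the recursive calls, the steps that act on $e$ are at most one call to $\Split$ per level, followed by at most two calls to $\Hang$. Their inputs are nested, so their losses are nonnegative and sum to $D$. If $e$ does not survive, exactly one of these steps cuts it.

\medskip\noindent\emph{Phase 1.}
Suppose $e$ is cut when a cluster $Y$ at level $i$ is split. By Lemmas~\ref{lem:inflate} and~\ref{lem:connection}, both $u$ and $v$ are within distance $2\Lambda R_i$ of $r_Y$ in $T$. So $d_T(u,v)\le4\Lambda R_i$, whatever the later random choices are.

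Let $L$ be the number of calls to $\Split$ that act on $e$; they occur at levels $0,\dots,L-1$. The event $L>i$ is determined before the splits at level $i$ are drawn. We may therefore apply Lemma~\ref{lem:split}(b) conditionally on the earlier levels, and bound the loss by $D$. The contribution of Phase 1 is at most
\begin{equation}\label{eq:phase1}
O(\ell(e))\cdot\E\Big[\sum_{i=0}^{L-1}\frac1{\theta_i}\log\frac{2+D}{\theta_i}\Big].
\end{equation}

If $i<L$, the cluster $Y$ at level $i$ containing $e$ is not final, and $w(X)-w(Y)\le D$. By \eqref{eq:final},
\[
(4/3)^i<M(1+D)^2.
\]
Hence $L=O(\log(2+D))$ in every outcome. Since $1/\theta_i=12(i+1)^2$, the sum in \eqref{eq:phase1} is $O(\log^4(2+D))$.

\medskip\noindent\emph{Phase 3.}
Suppose $e$ is cut by one of the two calls to $\Hang$. As shown in the proof of Lemma~\ref{lem:inflate}, Lemma~\ref{lem:hang}(a) applies to either call with $\gamma\le193$. Thus $d_T(u,v)=O(\ell(e)+t(u)+t(v))$, where $t$ is the distance to the path used in that call. This bound is fixed before the call draws its randomness. By Lemma~\ref{lem:hang}(b), the two calls contribute $O(\ell(e))\cdot\E[\log(2+D)]$.

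\medskip
As $D\ge1$, we have $\log^4(2+D)=O(D)$, and the lemma follows. We used only part (i) of the induction hypothesis, so the resulting constant $K$ is absolute.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rooted}(ii)]
Let $K$ be the constant of Lemma~\ref{lem:charge}. If $e$ survives in $Z$, then $d_T(u,v)=d_{T_Z}(u,v)$. By induction, its conditional expectation is at most $K\,w(Z)\,\ell(e)=K(w(X)-D)\ell(e)$. If $e$ does not survive, then $w(X)-D=0$. Hence
\[
\E[d_T(u,v)]\le K\,\ell(e)\,\E[D]+K\,\ell(e)\,\E[w(X)-D]=K\,w(X)\,\ell(e).\qedhere
\]
\end{proof}

The main theorem now follows.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Make $V$ a cluster by choosing any root, and let $T=\Build(V)$. By Theorem~\ref{thm:rooted}(ii), every edge $xy$ satisfies $\E[d_T(x,y)]\le K(k+1)\ell(xy)$. Summing over the edges of a shortest path from $u$ to $v$ gives $\E[d_T(u,v)]\le K(k+1)\,d_G(u,v)$.

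The recursion has depth at most $k+1$, and the calls at a given depth have disjoint inputs. In each call, Phase 1 has $O(\log(k+2))$ levels of disjoint clusters. Each call to $\Hang$ has at most $n$ nonempty rings, and each use of Lemma~\ref{lem:cones} takes at most $k+1$ rounds of shortest path computations. So the running time is polynomial.
\end{proof}

\appendix
\section{Deductions Using Known Results}\label{app}

We first explain why Theorem~\ref{thm:main} is tight. The diamond graph $D_h$ is obtained from a single edge by replacing, $h$ times over, every edge with two parallel paths of two edges each. It has $4^h$ edges and treewidth two. Gupta, Newman, Rabinovich and Sinclair~\cite{GNRS04} show that every distribution over dominating trees for $D_h$ has stretch $\Omega(h)$. An $n$-vertex graph of treewidth two has pathwidth $O(\log n)$~\cite{KS93}, so $D_h$ has pathwidth $O(h)$. This gives the lower bound $\Omega(k)$.

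Next we derive Corollary~\ref{cor:cuts}, by the duality argument of~\cite{Rac08,AF09}. For a spanning tree $T$, let $\mathrm{load}_T(f)=c(\delta(S_f))$ if $f\in T$, and $\mathrm{load}_T(f)=0$ otherwise. Given positive weights $(y_f)_{f\in E}$ summing to one, apply Theorem~\ref{thm:main} with lengths $\ell(f)=y_f/c(f)$. An edge $uv$ lies in $\delta(S_f)$ exactly when $f$ is on the path from $u$ to $v$ in $T$. Therefore
\[
\E\Big[\sum_{f\in E}y_f\,\frac{\mathrm{load}_T(f)}{c(f)}\Big]
=\sum_{uv\in E}c(uv)\,\E[d_T(u,v)]
\le O(k)\sum_{e\in E}c(e)\ell(e)=O(k).
\]
So for every such $y$, some spanning tree makes the sum on the left $O(k)$. There are finitely many spanning trees, so by continuity this remains true when some weights are zero. By the minimax theorem, there is one distribution over spanning trees with $\E[\mathrm{load}_T(f)]\le O(k)\,c(f)$ for all $f\in E$. Summing over $f\in\delta(S)$ proves the corollary.

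\end{document}
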